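\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\cyc}{\langle g\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Acylindrical hyperbolicity, free algebras and Weyl algebras]{Acylindrical hyperbolicity and automorphism groups of free associative algebras and Weyl algebras}
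\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over a field of characteristic zero, the automorphism group of the free associative algebra of any finite rank $N\ge3$ is acylindrically hyperbolic, and so is the automorphism group of every Weyl algebra. The same holds for the subgroups of tame automorphisms. In each case we construct a tame automorphism $g$ across whose axis degrees are multiplicative up to a factor of~$5$, and we deduce that $g$ is loxodromic and WPD for an action of the whole group on a quasi-tree. No information about generators of the group is needed. As applications, we obtain free normal subgroups, and we show that suitable random walks produce automorphisms with virtually cyclic centralizer.
\end{abstract}

\maketitle

\section{Introduction}

A single well-behaved isometry of a hyperbolic space can reveal a great deal about a group, even one for which no presentation is available. This principle is formalized by the notion of acylindrical hyperbolicity, for which we refer to \cite{Osin,DGO}.

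A group acts \emph{acylindrically} on a metric space if it acts by isometries and, for each $\kappa>0$, the number of elements displacing both of two sufficiently distant points by at most $\kappa$ is uniformly bounded. A group is \emph{acylindrically hyperbolic} if it is not virtually cyclic and has such an action, with unbounded orbits, on a Gromov-hyperbolic space.

Several automorphism groups of free objects belong to this class. This is the case for non-abelian free groups of finite rank \cite{GH} and for the polynomial ring in two variables \cite{MO}. Further examples are the plane Cremona group \cite{CL,DGO,Lonjou} and, by a theorem of Lamy and Przytycki \cite{LP}, the group of tame automorphisms of the polynomial ring in three variables in characteristic zero.

The purpose of this paper is to treat, in all ranks, the two basic noncommutative counterparts of the polynomial ring. Throughout, $\kk$ is a field of characteristic zero. We write $\F_N=\kk\langle x_0,\ldots,x_{N-1}\rangle$ for the \emph{free associative algebra} of rank~$N$. The \emph{Weyl algebra} $\A_n$ has generators $x=(x_1,\ldots,x_n)$, $y=(y_1,\ldots,y_n)$ and relations $[x_i,x_l]=[y_i,y_l]=0$, $[y_i,x_l]=\delta_{il}$. The \emph{degree} $|\phi|$ of a $\kk$-automorphism $\phi$ of either algebra is the largest total degree of the image of a generator. The group of \emph{tame} automorphisms is generated by the automorphisms of degree one and the elementary ones. For $\F_N$, an elementary automorphism adds to one generator a polynomial in the others. For $\A_n$, it has the form $(x,y)\mapsto(x,y+\nabla U(x))$ with $U$ a polynomial, as in \cite{BK}.

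The smallest ranks are well understood. The group $\Aut(\F_2)$ is isomorphic to $\Aut(\kk[x,y])$ \cite{Cz,ML70}, and $\Aut(\A_1)$ is isomorphic to the subgroup of automorphisms of Jacobian one \cite{Dixmier,ML84}. Their acylindrical hyperbolicity thus follows from \cite{MO}; normal subgroups had been constructed earlier by Danilov \cite{Danilov}. These results, like that of \cite{LP}, rest on a decomposition of the group as an amalgam. We know of no comparable description of $\Aut(\F_N)$ for $N\ge3$ or of $\Aut(\A_n)$ for $n\ge2$, and $\F_3$ is known to have automorphisms which are not tame \cite{Umirbaev}. To our knowledge, acylindrical hyperbolicity has not been established in these ranks, even for the tame subgroups. The result of \cite{LP} does provide an acylindrically hyperbolic quotient of $\Tame(\F_3)$, but the kernel is infinite.

Our substitute for an amalgam structure is an inequality between degrees. One always has $|\phi\psi|\le|\phi|\,|\psi|$, and the difficulty is to control the cancellation in a product of arbitrary automorphisms. From now on, $A$ denotes either $\F_N$ with $N\ge3$, or $\A_n$ with $n\ge1$.

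\begin{theorem}\label{T:Degree}
There exist a tame automorphism $g$ of $A$ and a map $\pi\colon\Aut(A)\to\Z$, satisfying $\pi(g\phi)=\pi(\phi)+1$, with the following property. If an integer $k$ lies between $\pi(\phi)$ and $\pi(\psi)$, at distance at least $6$ from each, then
$$|\phi^{-1}\psi|\ \ge\ \tfrac15\,|\phi^{-1}g^k|\,|g^{-k}\psi|.$$
\end{theorem}

If logarithms of degrees are read as distances, this says that $g^k$ lies almost between $\phi$ and $\psi$. Although the resulting space is not geodesic, this is enough to set up the projection machinery of Bestvina, Bromberg and Fujiwara \cite{BBF}. We obtain:

\begin{theorem}\label{T:WPD}
The group $\Aut(A)$ acts by isometries on a quasi-tree in such a way that $g$ is loxodromic and WPD.
\end{theorem}

The WPD property is recalled in Section~\ref{S:Reminders}. By Osin's criterion \cite{Osin}, our main result follows.

\begin{theorem}\label{T:Main}
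The groups $\Aut(\F_N)$ and $\Tame(\F_N)$ for $N\ge3$, and the groups $\Aut(\A_n)$ and $\Tame(\A_n)$ for $n\ge1$, are acylindrically hyperbolic. More generally, so is every subgroup of $\Aut(A)$ which contains $g$ and is not virtually cyclic.
\end{theorem}

We finish with some applications. The normal closure of a suitable power of $g$ is free, so that $\Tame(\A_n)$ is not simple. The kernel of the natural map from $\Aut(\F_N)$ to the automorphism group of the polynomial ring is itself acylindrically hyperbolic. Also, a long random walk on a finitely generated, non-virtually cyclic subgroup containing $g$ most likely ends at an automorphism whose centralizer in $\Aut(A)$ is virtually cyclic.

Several of our techniques have precedents. The automorphism $g$ generalizes the H\'enon maps of the plane, whose degree growth is described in \cite{FM}. Bounding cancellation by differentiation goes back to Shestakov and Umirbaev \cite{SU}; see \cite{MLY} for degree estimates in two-generated subalgebras of free algebras. Calvez and Wiest \cite{CW} prove WPD in Artin-Tits groups by means of an integer-valued projection to an axis, such that normal form paths between points with distant projections must follow the axis; our map $\pi$ plays the same role. For contraction in another asymmetric metric defined by stretch factors, see \cite{AK}.

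Section~\ref{S:Reminders} fixes notation and states the results we import. In Section~\ref{S:Blocking} we construct $g$, first for free algebras and then for Weyl algebras, and prove Theorem~\ref{T:Degree}. Theorems~\ref{T:WPD} and~\ref{T:Main} are proved in Section~\ref{S:AH}, and the applications are given in Section~\ref{S:Generic}.

\section{Reminders}\label{S:Reminders}

\subsection{Degrees and frames}
We denote by $\deg$ the total degree on $A$ in the standard generators; for $\A_n$ this is the Bernstein degree. The associated graded algebra is $\F_N$ itself in the first case, and a polynomial ring in $2n$ variables in the second. In particular $\deg(PQ)=\deg P+\deg Q$, and nonconstant elements have degree at least~$1$. We also use the notation $|\theta|$ for a derivation~$\theta$: it is the largest degree of the image of a generator.

A \emph{frame} is the image of the tuple of standard generators under an automorphism~$\phi$. The degree of $P\in A$ with respect to this frame is
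$$v_\phi(P)=\deg\phi^{-1}(P).$$
Thus $|\phi^{-1}\psi|$ is the maximum of $v_\phi$ on the frame of~$\psi$. For a tuple $u$ of elements of~$A$, we write $v_\phi(u)$ for the maximum of $v_\phi$ on its components. Since $\deg\phi(P)\le|\phi|\deg P$, the formula
\begin{equation}\label{E:Metric}
d(\phi,\psi)=\log|\phi^{-1}\psi|+\log|\psi^{-1}\phi|
\end{equation}
defines a left-invariant pseudo-metric on $\Aut(A)$.

We need two classical facts. Every derivation of $\A_n$ is inner \cite[4.6.8]{DixmierBook}. The group algebra of a bi-orderable group embeds in a division ring, by the Mal'cev--Neumann construction \cite[\S14]{Lam}.

\subsection{WPD elements and projections}
Let a group $G$ act by isometries on a hyperbolic space $X$, and let $o\in X$. An element $g$ is \emph{loxodromic} if $k\mapsto g^ko$ is a quasi-isometric embedding. It is \emph{WPD} \cite{BF} if for each $\kappa>0$ there is an $M$ such that only finitely many elements of $G$ move both $o$ and $g^Mo$ by at most~$\kappa$. Neither condition depends on $o$, and both pass to subgroups containing~$g$.

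\begin{theorem}[{\cite[Theorem 1.2]{Osin}}]\label{T:Osin}
A group which is not virtually cyclic, and acts on a hyperbolic space with a loxodromic WPD element, is acylindrically hyperbolic.
\end{theorem}

Let $\mathbf Y$ be a family of geodesic metric spaces. Suppose that a nonempty subset $p_Y(X)\subset Y$ is given for all $X\ne Y$ in~$\mathbf Y$, and put $d_Y(X,W)=\diam(p_Y(X)\cup p_Y(W))$. The \emph{projection axioms} require a constant $\xi$ such that:
\begin{itemize}
\item[(P0)] every set $p_Y(X)$ has diameter at most $\xi$;
\item[(P1)] for distinct $X,Y,W$, at most one of $d_X(Y,W)$, $d_Y(X,W)$, $d_W(X,Y)$ exceeds $\xi$;
\item[(P2)] for all $X,W$, only finitely many $Y$ satisfy $d_Y(X,W)>\xi$.
\end{itemize}

\begin{theorem}[{\cite[Theorems A and B]{BBF}}]\label{T:BBF}
Suppose that the projection axioms hold, and that the members of $\mathbf Y$ are copies of one quasi-tree. Then there is a quasi-tree $\mathcal C(\mathbf Y)$ containing disjoint, isometrically embedded copies of the members of~$\mathbf Y$, such that the nearest point projection of one copy to another is uniformly bounded. A group which acts isometrically on the disjoint union of the members of~$\mathbf Y$, preserving the projections, acts isometrically on $\mathcal C(\mathbf Y)$, extending this action.
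\end{theorem}

\section{Blocking automorphisms}\label{S:Blocking}

The next definition lists everything that we shall use about~$g$. We borrow the word ``blocking'' from the theory of braid normal forms \cite{CarusoWiest}.

\begin{definition}
An automorphism $g$ of $A$ is \emph{blocking} if there is a map $\pi\colon\Aut(A)\to\Z$, with $\pi(g\phi)=\pi(\phi)+1$, such that the following conditions hold.
\begin{itemize}
\item[(B1)] $|\phi^{-1}g^k|\ge2^{|k-\pi(\phi)|-1}$ for all $\phi\in\Aut(A)$ and $k\in\Z$.
\item[(B2)] Every nonzero $P\in A$ has at least one of the following two properties:
\begin{itemize}
\item[(a)] $v_\phi(P)\ge\frac15|\phi^{-1}|\deg P$ for all $\phi$ with $\pi(\phi)\le-1$;
\item[(b)] $v_\phi(P)\ge\frac15|\phi^{-1}g^2|\,v_{g^2}(P)$ for all $\phi$ with $\pi(\phi)\ge3$.
\end{itemize}
\item[(B3)] If $\theta$ is a derivation of $A$ and $|g^{-k}\theta g^k|$ is bounded above for $k\in\Z$, then $\theta=0$.
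\end{itemize}
\end{definition}

\begin{proposition}\label{P:Exists}
The algebra $A$ has a tame blocking automorphism. It can be given by formulas with rational coefficients which do not depend on~$\kk$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:Degree}, assuming Proposition~\ref{P:Exists}]
Let $g$ be tame and blocking. By multiplying $\phi$ and $\psi$ on the left by a power of~$g$, we can give $k$ any value we like.

If $\pi(\phi)<\pi(\psi)$, we take $k=0$. Let $P$ be a component of the frame of $\psi$ with $\deg P=|\psi|$. We have $v_\psi(P)=1$, whereas $|\psi^{-1}g^2|\ge8$ by (B1). So $P$ does not satisfy (b), and (a) gives $|\phi^{-1}\psi|\ge v_\phi(P)\ge\frac15|\phi^{-1}|\,|\psi|$.

If $\pi(\phi)>\pi(\psi)$, we take $k=2$, and we choose the component $P$ so that $v_{g^2}(P)=|g^{-2}\psi|$. Now $\pi(\psi)\le-4$, so $|\psi^{-1}|\ge8$ and (a) fails. Property (b) gives the desired inequality.
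\end{proof}

The rest of this section is the proof of Proposition~\ref{P:Exists}. The two subsections are independent of each other.

\subsection{Free associative algebras}
Here $A=\F_N$ with $N\ge3$. We set
$$L=2N,\qquad D=4(N+1)N^N.$$
Consider letters $x_i$, $i\in\Z$. For $j\in\Z$ we form a word $w_j$ in $x_{j+1},\ldots,x_{j+N-1}$ as follows. We write the letters of even index in decreasing order of index, followed by those of odd index in increasing order. Then, if $j\equiv0\pmod L$, we replace $x_{j+N-1}$ by $x_{j+N-1}^D$; and if $j\equiv-1\pmod L$, we replace $x_{j+1}$ by $x_{j+1}^D$.

Starting from the generators $x_0,\ldots,x_{N-1}$, the recurrence
\begin{equation}\label{E:FreeRec}
x_j+x_{j+N}=w_j\qquad(j\in\Z)
\end{equation}
gives every letter a value in~$A$. Each tuple $(x_j,\ldots,x_{j+N-1})$ is the frame of a tame automorphism, and we denote by $\delta_j$ the degree with respect to it. Let $g$ be the automorphism with frame $(x_L,\ldots,x_{L+N-1})$. Since the recurrence is $L$-periodic, $g(x_i)=x_{i+L}$ for all~$i$, and $v_{g^k}=\delta_{kL}$.

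We first describe a basis of $A$ which computes all the degrees $\delta_j$ at once. A word in the letters $x_i$ is \emph{reduced} if none of the $w_j$ occurs in it as a consecutive subword.

\begin{lemma}\label{L:NormalForm}
The reduced words form a basis of $A$. For every $K\in\Z$ and every nonzero $P\in A$, the degree $\delta_K(P)$ is the maximum of $\delta_K$ on the reduced words which appear in~$P$. Moreover,
\begin{equation}\label{E:DegRec}
\delta_K(x_{j+N})=\delta_K(w_j)\ \text{ for }j\ge K,\qquad \delta_K(x_j)=\delta_K(w_j)\ \text{ for }j<K.
\end{equation}
\end{lemma}

\begin{proof}
This is an instance of the diamond lemma \cite{Bergman}; we give the details. The word $w_j$ has exactly one \emph{junction}, meaning a letter of even index followed by one of odd index. The two letters concerned are $x_{j+1}$ and $x_{j+2}$, so they determine~$j$. Suppose that occurrences of $w_i$ and $w_j$ in some word share a position. If this position carries an even index, both junctions end at the first odd letter to its right. Otherwise both begin at the first even letter to its left. Hence the two occurrences coincide. In other words, distinct occurrences are disjoint.

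Fix $K$. Define a monoid homomorphism $\sigma$, from all words to words in $x_K,\ldots,x_{K+N-1}$, as follows. It fixes these $N$ letters, and recursively $\sigma(x_{j+N})=\sigma(w_j)$ for $j\ge K$ and $\sigma(x_j)=\sigma(w_j)$ for $j<K$. For $j\ge K$ we have, by induction, $\delta_K(x_j)\le\delta_K(x_{j+1})<\delta_K(w_j)$, so that $x_{j+N}$ and $w_j$ have the same leading term. The case $j<K$ is symmetric. This proves \eqref{E:DegRec}, and shows that every word $u$ equals $\sigma(u)$ plus terms of smaller degree~$\delta_K$.

Consider the rewriting rules $w_j\to x_{j+N}$ for $j\ge K$, and $w_j\to x_j$ for $j<K$. They shorten words and preserve~$\sigma$. Since distinct occurrences are disjoint, any two rewritings of a word commute, so each word has a unique reduced descendant. Every word $u$ is a descendant of $\sigma(u)$. It follows that $\sigma$ is a bijection from the reduced words to the monomials in $x_K,\ldots,x_{K+N-1}$. Thus each monomial is the leading term of exactly one reduced word, which implies the first two assertions.
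\end{proof}

The next two lemmas bound the cancellation in an arbitrary frame. We view $A$-bimodules as left modules over the graded algebra $A^e=A\otimes A^{\mathrm{op}}$, and we use the Jacobian matrix with entries in $A^e$, as in \cite{DL}.

\begin{lemma}\label{L:Jacobian}
Let $u$ be a frame whose components have degree at most~$a$, and let $x=(x_0,\ldots,x_{N-1})$. There is an $N\times N$ matrix $J'$ over $A^e$, with entries of degree at most $(N-1)a$, such that $\theta(x)=J'\theta(u)$ for every derivation $\theta$ of $A$ into a bimodule.
\end{lemma}

\begin{proof}
Expressing each of the two frames in terms of the other, the Leibniz rule gives matrices $J$ and $J'$ with $\theta(u)=J\theta(x)$ and $\theta(x)=J'\theta(u)$ for all~$\theta$. The entries of $J$ have degree at most~$a$. A derivation into $A^e$ can be prescribed freely on a frame, so $J$ and $J'$ are mutually inverse.

The algebra $A^e$ embeds in the group algebra of a product of two free groups, hence in a division ring~$\Delta$. Multiplying the homogeneous component of degree $i$ by $s^i$, we obtain a degree-preserving ring embedding of $A^e$ into the polynomial ring $\Delta[s]$. Let $V_r\subset\Delta[s]^N$ be the right $\Delta$-vector space of columns of degree at most~$r$; it has dimension $N(r+1)$.

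Let $c$ be a column of $J'$, of degree~$r$. Since $Jc$ has degree~$0$, the injective linear map $J$ sends
$$V_r\oplus sc\,\Delta\oplus\cdots\oplus s^{r+a}c\,\Delta$$
into $V_{r+a}$. Comparing dimensions, we get $r+a\le Na$.
\end{proof}

\begin{lemma}\label{L:FreeCancel}
Let $(y_1,\ldots,y_{N-1},z)$ be a frame with $\deg y_i\le\deg z=a$ for all~$i$. Let $P=P(y,z)$ be nonzero, of total degree $m$ in $y$ and of degree $\ell$ in~$z$. Then
$$\deg P\ge a(\ell-Nm).$$
\end{lemma}

\begin{proof}
Adjoin new free variables $t_1,\ldots,t_{N-1}$ to $A$, and extend $\deg$ by giving them degree~$0$. Let $\theta$ be the derivation with $\theta(y_i)=t_i$ and $\theta(z)=\theta(t_i)=0$. By Lemma~\ref{L:Jacobian}, $\theta$ raises degrees by at most $(N-1)a$. Taylor's formula reads
$$P(y+t,z)=\sum_{i=0}^m\frac{\theta^i(P)}{i!}.$$
The $i$th term is homogeneous of degree $i$ in $t$, and its degree is at most $\deg P+i(N-1)a$. We now apply the endomorphism which fixes $A$ and sends $t$ to $t-y$. It raises the degree of the $i$th term by at most $ia$. Therefore
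$$\deg P(t,z)\le\deg P+Nma.$$
On the other hand, the leading form of $z$ and the variables $t_i$ freely generate a free subalgebra, so $\deg P(t,z)=a\ell$.
\end{proof}

We can now define the projection. Given $\phi\in\Aut(A)$, put $a_i=v_\phi(x_i)\ge1$ and $b_j=v_\phi(w_j)$. Thus $b_j\ge a_{j+1}+\cdots+a_{j+N-1}$. We call an index $j$ \emph{rising} if $a_j<b_j$. In this case $a_{j+N}=b_j$ by \eqref{E:FreeRec}, and $j+1$ is also rising, because $a_{j+1}<a_{j+N}<b_{j+1}$. Symmetrically, $j$ is \emph{falling} if $a_{j+N}<b_j$; then $a_j=b_j$, and $j-1$ is falling. No index is both rising and falling.

If $a_s$ is minimal among the $a_i$, then $s$ is rising and $s-N$ is falling. So there is a least rising index $r\le s$, and all $j\le r-N$ are falling. We set
$$\pi(\phi)=\lfloor r/L\rfloor.$$
Replacing $\phi$ by $g\phi$ shifts the sequence $(a_i)$ by $L$, so $\pi(g\phi)=\pi(\phi)+1$.

\begin{proof}[Proof of Proposition~\ref{P:Exists} for $\F_N$]
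(B1) For $k\ge\pi(\phi)+1$, all indices $j\ge kL-1$ are rising. Hence $|\phi^{-1}g^k|=a_{kL+N-1}$, and $a_{i+2}\ge a_{i+1}+a_i\ge2a_i$ for $i\ge kL+N-1$. So $|\phi^{-1}g^k|$ at least doubles when $k$ increases by one. Similarly, for $k\le\pi(\phi)-1$ all $j\le kL$ are falling, and $|\phi^{-1}g^k|=a_{kL}$ at least doubles when $k$ decreases by one.

(B2) Put $K=2L$ and $\varepsilon=\frac1{4(N+1)}=N^N/D$. We show that (a) holds if $\delta_0(P)\ge\delta_K(P)$. The argument uses only Lemmas~\ref{L:NormalForm} and~\ref{L:FreeCancel} and the exponents in the words $w_j$, not the order of their letters. These exponents are invariant under the reflection $i\mapsto K+N-1-i$ of the indices, which exchanges the two frames. So the same argument shows that (b) holds if $\delta_0(P)\le\delta_K(P)$; note that $K$ is falling when $\pi(\phi)\ge3$.

Write the standard frame as $(y,z)$, with $y=(x_0,\ldots,x_{N-2})$ and $z=x_{N-1}$. Let $e_i$ be the total degree of $x_i$ in~$y$. We claim that
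\begin{equation}\label{E:Small}
e_i\le\varepsilon\,\delta_0(x_i)\ \text{ for }i\ge N-1,\qquad e_i\le\varepsilon\,\delta_K(x_i)\ \text{ for }i\le N-2.
\end{equation}
We have $e_{N-1}=0$, and the only repeated letter in any of $w_0,\ldots,w_{N-2}$ is the letter $x_{N-1}$ in~$w_0$. Hence, for $N\le i\le2N-2$, we get $e_i\le(N-1)^{i-N+1}\le N^N$, while $\delta_0(x_i)\ge\delta_0(x_N)\ge D$. For $i\ge2N-1$, the formula $x_i=w_{i-N}-x_{i-N}$ involves only indices at least $N-1$, so the first inequality follows by induction from \eqref{E:DegRec}.

For the second, note that $\delta_K(x_i)\ge\delta_K(x_{K-1})\ge D=D\,\delta_0(x_i)$ for $0\le i\le N-1$. By \eqref{E:DegRec}, the inequality $\delta_K(x_i)\ge D\,\delta_0(x_i)$ propagates to all $i<0$. Since $e_i\le\delta_0(x_i)$ and $1/D\le\varepsilon$, the claim follows.

Let $m$ and $\ell$ be the degrees of $P$ in $y$ and in~$z$. We add up \eqref{E:Small} over the letters of each reduced word appearing in~$P$. By Lemma~\ref{L:NormalForm},
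$$m\le\varepsilon\,\delta_0(P)+\varepsilon\,\delta_K(P)\le2\varepsilon\deg P.$$
If $\pi(\phi)\le-1$, then $-1$ is rising, so $v_\phi(y)\le v_\phi(z)=|\phi^{-1}|$. We apply Lemma~\ref{L:FreeCancel} to the frame $\phi^{-1}(y,z)$ and the element $\phi^{-1}(P)$. As $\ell\ge\deg P-m$, we obtain
$$v_\phi(P)\ge|\phi^{-1}|\big(\deg P-(N+1)m\big)\ge\tfrac12|\phi^{-1}|\deg P.$$

(B3) Suppose that $|g^{-k}\theta g^k|\le R$ for all~$k$. By the Leibniz rule, $\delta_K(\theta P)\le\delta_K(P)+R$ for all $P$ and all $K\in L\Z$. So every reduced word $u$ appearing in $\theta(x_j)$ satisfies
$$\delta_K(u)\le\delta_K(x_j)+R\qquad(K\in L\Z).$$
For fixed $i$, \eqref{E:DegRec} shows that both $\delta_K(x_i)$ and $\delta_K(x_{i+1})-\delta_K(x_i)$ tend to infinity as $K\to-\infty$. Hence $u$ has no letter of index larger than $j$, and if $u$ contains $x_j$ then $u=x_j$. Letting $K\to+\infty$ excludes letters of index smaller than~$j$. Therefore $\theta(x_j)=\lambda_jx_j+\mu_j$ for some $\lambda_j,\mu_j\in\kk$.

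Let $\lambda(w_j)$ be the sum of the $\lambda_i$ over the letters of $w_j$, counted with multiplicity. Applying $\theta$ to \eqref{E:FreeRec} gives
$$\lambda_jx_j+\lambda_{j+N}x_{j+N}+\mu_j+\mu_{j+N}=\lambda(w_j)(x_j+x_{j+N})+\sum_{i=j+1}^{j+N-1}n_i\mu_i\,w_j^{(i)},$$
where $n_i\in\{1,D\}$ is the exponent of $x_i$ in $w_j$, and $w_j^{(i)}$ is obtained by deleting one letter~$x_i$. The words $1$, $x_j$, $x_{j+N}$ and $w_j^{(i)}$ are reduced and distinct. So all $\mu_i$ vanish, and $\lambda_j=\lambda_{j+N}=\lambda(w_j)$. Put $S=\lambda_1+\cdots+\lambda_N$. For $1\le j\le N$ the word $w_j$ has no repeated letter, whence $2\lambda_j=S$. Summing, we get $2S=NS$. As $N\ge3$, we conclude that $S=0$ and $\theta=0$.
\end{proof}

\subsection{Weyl algebras}
Here $A=\A_n$, and we set $L=2n$. For an $n$-tuple $z$, let $z^{[5]}$ be the tuple of the fifth powers of its components. To a matrix $T_j\in GL_n(\Q)$ we associate the polynomial map
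$$f_j(z)=T_j^{\,t}\,(T_jz)^{[5]}.$$
It is the gradient of $\frac16\sum_i(T_jz)_i^6$, and it vanishes only at the origin. Its differential at $z$ is invertible when no coordinate of $T_jz$ vanishes.

\begin{lemma}\label{L:Matrices}
One can choose $T_1,\ldots,T_n$ with the following property. Let $\zeta_1$ be a nonzero $n$-tuple over a field of characteristic zero, and put $\zeta_{j+1}=f_j(\zeta_j)$. Then, for some $j\in\{1,\ldots,n\}$, the differential of $f_j$ at $\zeta_j$ is invertible.
\end{lemma}

\begin{proof}
Let $X_j\subset\mathbb P^{n-1}$ be the closed set of points $[\zeta_1]$ such that each of $T_1\zeta_1,\ldots,T_j\zeta_j$ has a vanishing coordinate. Suppose that $T_1,\ldots,T_{j-1}$ have been chosen, and pick a $\overline\Q$-point in each irreducible component of $X_{j-1}$. Since $GL_n(\Q)$ is Zariski dense, we can choose $T_j$ so that none of these finitely many points lies in $X_j$. By induction $\dim X_j\le n-1-j$, so $X_n$ is empty. By the Nullstellensatz it has no points over any extension of~$\Q$.
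\end{proof}

We extend the sequence to all $j\in\Z$ by requiring $T_{1-j}=T_j=T_{j+L}$. Define $n$-tuples $q_j$ of elements of $A$ by $q_0=x$, $q_1=y$ and
\begin{equation}\label{E:WeylRec}
q_{j-1}+q_{j+1}=f_j(q_j)\qquad(j\in\Z).
\end{equation}
Because $f_j$ is a gradient, each pair $(q_j,q_{j+1})$ is the frame of a tame automorphism. Let $g$ be the one with frame $(q_L,q_{L+1})$; then $g(q_j)=q_{j+L}$ for all~$j$. The anti-automorphism exchanging $x$ and $y$ preserves degrees and sends $q_j$ to $q_{1-j}$. So each statement below has a \emph{mirror image}, obtained by replacing the indices $j$ by $1-j$.

Fix $\phi\in\Aut(A)$, and put $v=v_\phi$ and $a_j=v(q_j)\ge1$. The graded algebra of $v$ is a commutative domain. Let $\bar q_j\neq0$ be the image of the tuple $q_j$ in its component of degree~$a_j$. If $H$ is a homogeneous polynomial of degree $s$, then $v(H(q_j))\le sa_j$, with equality exactly when $H(\bar q_j)\ne0$. In particular $v(f_j(q_j))=5a_j$, and \eqref{E:WeylRec} gives
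\begin{equation}\label{E:Growth}
a_{j-1}\le a_j\quad\Longrightarrow\quad a_{j+1}=5a_j\ \text{ and }\ \bar q_{j+1}=f_j(\bar q_j).
\end{equation}
Since the $a_j$ are positive integers, the set of $j$ with $a_j\le a_{j+1}$ is therefore a half-line, bounded below. We define
$$\pi(\phi)=\min\{k\in\Z:\ a_{kL}\le a_{kL+1}\}.$$
Clearly $\pi(g\phi)=\pi(\phi)+1$.

For a nonzero $P\in A$, let $m_j=m_j(P)$ be the largest $m$ such that some $m$-fold iterated commutator of $P$ with components of $q_j$ is nonzero. In the frame $(q_j,q_{j+1})$, the element $P$ thus has degree $m_j$ in $q_{j+1}$ and degree $m_{j+1}$ in~$q_j$. The following convexity property takes the place of Lemma~\ref{L:NormalForm}.

\begin{lemma}\label{L:Convex}
For all $j$ we have $m_{j-1}+m_{j+1}\ge5m_j$. Consequently, if $m_{j+1}\le m_j$, then $m_{i-1}\ge4m_i$ for all $i\le j$.
\end{lemma}

\begin{proof}
Put $z=T_jq_j$, $p=(T_j^{\,t})^{-1}q_{j+1}$ and $p'=(T_j^{\,t})^{-1}q_{j-1}$, so that $p+p'=z^{[5]}$. The monomials $z^\alpha p^\beta$ form a basis of $A$, and so do the monomials $z^\alpha p'^\beta$. Giving them the weight $|\alpha|+5|\beta|$ defines the same filtration in both cases. Its graded algebra is the commutative polynomial ring $\kk[z,p]=\kk[z,p']$.

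The leading form $\bar P$ of $P$ has weight $w\ge5m_j$. Its degree in $z$ is at most $m_{j+1}$ when it is written in terms of $(z,p)$, and at most $m_{j-1}$ when it is written in terms of $(z,p')$.

Over $\overline\kk$, consider the $5^n$ automorphisms which multiply the $z_i$ by fifth roots of unity and fix $p$, hence also~$p'$. The product $R$ of the images of $\bar P$ under these automorphisms is a nonzero element of $\overline\kk[z^{[5]},p]=\overline\kk[p,p']$. It is homogeneous of degree $5^{n-1}w$ in $(p,p')$. Substituting $p'=z^{[5]}-p$ and comparing degrees in $z$, we find $5\deg_{p'}R\le5^nm_{j+1}$. Likewise $5\deg_pR\le5^nm_{j-1}$. Hence $w\le m_{j-1}+m_{j+1}$. The last assertion follows by downward induction.
\end{proof}

\begin{lemma}\label{L:WeylCancel}
If $a_0\le a_1$ and $m_{n+2}\le m_{n+1}$, then $v(P)\ge\frac15a_1\deg P$.
\end{lemma}

\begin{proof}
By \eqref{E:Growth} and Lemma~\ref{L:Matrices}, there is $j\in\{1,\ldots,n\}$ such that the differential of $f_j$ at $\bar q_j$ is invertible. We have $a_{j-1}\le a_j=5^{j-1}a_1$ and $a_{j+1}=5a_j$. Put $m=m_j$ and $e=m_{j+1}$, so that $m\ge4e$ by Lemma~\ref{L:Convex}. Write
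$$P=\sum_{|\alpha|\le e}q_j^\alpha\,P_\alpha(q_{j+1}),$$
and choose $\alpha$ so that the commutative polynomial $Q=P_\alpha$ has degree~$m$. We shall estimate $v(Q(q_{j+1}))$ from both sides.

The derivations $\partial_i=\ad(q_{j+1,i})$ differentiate with respect to $q_j$ and kill $q_{j+1}$. Each raises $v$ by at most $a_{j+1}$. Taylor's formula gives
$$\alpha!\,Q(q_{j+1})=\sum_{|\beta|\le e-|\alpha|}\frac{(-q_j)^\beta}{\beta!}\,\partial^{\alpha+\beta}P,$$
and therefore
\begin{equation}\label{E:Upper}
v(Q(q_{j+1}))\le v(P)+e(a_j+a_{j+1})=v(P)+6ea_j.
\end{equation}

For the lower bound, let $Q_m$ be the top homogeneous part of $Q$, and let $H=Q_m\circ f_j$. By \eqref{E:WeylRec}, we have $Q(q_{j+1})=H(q_j)+S$, where $S$ has degree less than $5m$ in the frame $(q_{j-1},q_j)$. By the choice of $j$, the order of vanishing of $H$ at $\bar q_j$ equals that of $Q_m$ at $f_j(\bar q_j)$, which is at most~$m$. So some partial derivative $H'$ of $H$, of order $\nu\le m$, satisfies $H'(\bar q_j)\ne0$.

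Apply to $Q(q_{j+1})$ the corresponding product of $\nu$ derivations $-\ad(q_{j-1,i})$. The result is $H'(q_j)+S'$, where $S'$ has degree less than $5m-\nu$ in the frame $(q_{j-1},q_j)$. As $a_{j-1}\le a_j$, we have $v(S')<(5m-\nu)a_j=v(H'(q_j))$. Each of the $\nu$ derivations raises $v$ by at most $a_j$, so
\begin{equation}\label{E:Lower}
v(Q(q_{j+1}))\ge(5m-2\nu)a_j\ge3ma_j.
\end{equation}

Together with $m\ge4e$, the inequalities \eqref{E:Upper} and \eqref{E:Lower} give $v(P)\ge(3m-6e)a_j\ge(m+e)a_j$. Finally, the components of $q_j$ and $q_{j+1}$ have degree at most $5^j$, so $\deg P\le5^j(m+e)$. Since $a_j=5^{j-1}a_1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Exists} for $\A_n$]
(B1) By \eqref{E:Growth} and its mirror image, $|\phi^{-1}g^k|=\max(a_{kL},a_{kL+1})$ is at least $5^{L(k-\pi(\phi))}$ for $k\ge\pi(\phi)$, and at least $5^{L(\pi(\phi)-1-k)}$ for $k<\pi(\phi)$.

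(B2) If $m_{n+2}\le m_{n+1}$, then Lemma~\ref{L:WeylCancel} gives (a). Otherwise Lemma~\ref{L:Convex} shows that $m_j\le m_{j+1}$ for all $j\ge n+1$; in particular $m_{2L-n-1}\le m_{2L-n}$. If $\pi(\phi)\ge3$, then also $a_{2L+1}\le a_{2L}$. These are the hypotheses of the mirror image of Lemma~\ref{L:WeylCancel}, applied to $g^{-2}\phi$ and $g^{-2}(P)$, and its conclusion is~(b).

(B3) A nonzero derivation has the form $\theta=\ad P$ with $P$ nonconstant. Then
$$|g^{-k}\theta g^k|=\deg g^{-k}(P)-1\ge\max(m_{kL},m_{kL+1})-1.$$
As $m_0$ and $m_1$ are not both zero, Lemma~\ref{L:Convex} or its mirror image shows that $m_j$ tends to infinity in at least one direction.
\end{proof}

\section{Acylindrical hyperbolicity}\label{S:AH}

We now prove Theorems~\ref{T:WPD} and~\ref{T:Main}. The first step is to show that few automorphisms can almost preserve a long segment of the axis of~$g$.

\begin{lemma}\label{L:Finite}
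Suppose that $\kk$ is algebraically closed and that $g$ satisfies \textup{(B3)}. For every $R>0$ and $\epsilon=\pm1$ there is an $M$ such that the set
$$Z^\epsilon(R,M)=\{h\in\Aut(A):\ d(hg^k,g^{\epsilon k})\le R\ \text{ for all }|k|\le M\}$$
is finite.
\end{lemma}

\begin{proof}
Put $h_k=g^{-\epsilon k}hg^k$ and $B=e^R$. The set in question is contained in
$$X_M=\{h:\ |h_k|\le B\text{ and }|h_k^{-1}|\le B\ \text{ for all }|k|\le M\}.$$
We use as coordinates the coefficients of the images of the generators under $h$ and $h^{-1}$. The conditions that these define mutually inverse endomorphisms are polynomial equations, and so are the degree bounds. Thus the $X_M$ form a decreasing sequence of algebraic subsets of one affine space, which stabilizes at some set~$X$.

Suppose that $X$ is infinite. Then the reduced variety $X$ has a nonzero tangent vector at some point~$h$. This is an automorphism $\tilde h\ne h$ of $A\otimes\kk[\eta]/(\eta^2)$ which is congruent to $h$ modulo $\eta$ and satisfies all the equations above. In particular $|\tilde h_k|\le B$ for all $k\in\Z$. We can write $h^{-1}\tilde h=\mathrm{id}+\eta\theta$, where $\theta$ is a nonzero derivation of~$A$. Then $\mathrm{id}+\eta\,g^{-k}\theta g^k=h_k^{-1}\tilde h_k$ has degree at most $B^2$ for all $k$, contradicting (B3).
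\end{proof}

The second step no longer involves algebras. It is a variant of \cite[Theorem H]{BBF} for spaces which need not be geodesic.

\begin{proposition}\label{P:Criterion}
Let $G$ be a group with a left-invariant pseudo-metric $d$. Let $g\in G$, let $\pi\colon G\to\Z$ be a map, and let $C$ be a positive integer. Assume that:
\begin{itemize}
\item[(i)] $\pi(g\phi)=\pi(\phi)+1$ for all $\phi$, and $d(1,g^k)$ is unbounded;
\item[(ii)] if $\pi(\phi)+C\le k\le\pi(\psi)-C$, then $d(\phi,\psi)\ge d(\phi,g^k)+d(g^k,\psi)-C$;
\item[(iii)] for all $R$ and $\epsilon=\pm1$, the subset $Z^\epsilon(R,M)$ of $G$, defined as in Lemma~\ref{L:Finite}, is finite for large $M$.
\end{itemize}
Then $G$ acts on a quasi-tree in such a way that $g$ is loxodromic and WPD.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{T:WPD} and~\ref{T:Main}, assuming Proposition~\ref{P:Criterion}]
Extension of scalars embeds $\Aut(A)$ in $\Aut(A\otimes\overline\kk)$, and $g$ is given by the same formulas over both fields. So, for Theorem~\ref{T:WPD}, we may assume that $\kk$ is algebraically closed. We apply the proposition to the pseudo-metric \eqref{E:Metric}, with $C=6$. Condition (i) follows from (B1). Condition (ii) follows from Theorem~\ref{T:Degree}, applied to both $(\phi,\psi)$ and $(\psi,\phi)$, because $2\log5<6$. Condition (iii) is Lemma~\ref{L:Finite}.

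Theorem~\ref{T:Main} now follows from Theorem~\ref{T:Osin}. Indeed $\Tame(A)$ contains $g$, and it is not virtually cyclic, since it contains the additive group of~$\kk$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Criterion}]
Subtracting a constant from $\pi$ and enlarging $C$, we may assume that $\pi(g^k)=k$. The symbol $O(1)$ denotes a quantity bounded in terms of the data $(G,d,g,\pi,C)$ only.

\emph{Step 1: distances.} The function $f(k)=d(1,g^k)$ is subadditive, and (ii) gives $f(i+j)\ge f(i)+f(j)-O(1)$ for $i,j\ge0$. By Fekete's lemma, $f(k)=\tau|k|+O(1)$, where $\tau>0$ by (i). We rescale $d$, enlarging $C$ if necessary, so that $\tau=1$.

Put $r(\phi)=d(\phi,g^{\pi(\phi)})$. Then
\begin{equation}\label{E:ToAxis}
d(\phi,g^k)=r(\phi)+|k-\pi(\phi)|+O(1).
\end{equation}
Indeed, this follows from the triangle inequality if $|k-\pi(\phi)|<2C$, and otherwise from (ii), applied at the integer $\pi(\phi)\pm C$. Using (ii) once more, we get
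\begin{equation}\label{E:Across}
d(\phi,\psi)=r(\phi)+|\pi(\phi)-\pi(\psi)|+r(\psi)+O(1)\quad\text{if }|\pi(\phi)-\pi(\psi)|\ge2C.
\end{equation}
In particular, $|\pi(\phi)-\pi(\psi)|\le d(\phi,\psi)+O(1)$ for all $\phi,\psi$.

\emph{Step 2: translates of the axis.} We claim that there is an $R_0$ with the following property. For every $M$, if the diameter of $\pi(h\cyc)$ is large enough in terms of $M$, then $h\in\cyc Z^\epsilon(R_0,M)\cyc$ for some $\epsilon=\pm1$.

Write $\pi_j=\pi(hg^j)$ and $r_j=r(hg^j)$, and take $i<l$ with $|\pi_i-\pi_l|$ large. Since $\pi_{j+1}-\pi_j=O(1)$, there is an interval $I=[j_0-M,j_0+M]$ between $i$ and $l$ on which $\pi_j$ stays at distance at least $2C$ from $\pi_i$ and~$\pi_l$. For $j\in I$ we have
$$d(hg^i,hg^j)+d(hg^j,hg^l)=d(hg^i,hg^l)+O(1).$$
Substituting \eqref{E:Across} in all three terms shows that $r_j=O(1)$. Consequently $|\pi_j-\pi_{j'}|=|j-j'|+O(1)$ for $j,j'\in I$. Comparing each $j$ with the two endpoints of $I$, we find a sign $\epsilon$ such that $\pi_{j_0+k}=\pi_{j_0}+\epsilon k+O(1)$ for $|k|\le M$. So $g^{-\pi_{j_0}}hg^{j_0}\in Z^\epsilon(R_0,M)$, with $R_0$ independent of $h$ and~$M$. This proves the claim.

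By (iii), the decreasing sets $Z^\epsilon(R_0,M)$ are eventually equal to a finite set $Z^\epsilon$, and $g^{-\epsilon}Z^\epsilon g=Z^\epsilon$. Let $Z=Z^{+1}\cup Z^{-1}$, so that $\cyc Z\cyc=\cyc Z$. Let $E$ be the subgroup of those $h$ for which $h\cyc$ lies at finite Hausdorff distance from~$\cyc$. It contains $\cyc Z$. Conversely, if $h\in E$ then $\pi(h\cyc)$ is unbounded, so $h\in\cyc Z$ by the claim. Thus $E=\cyc Z$ is virtually cyclic, and the claim also gives
\begin{equation}\label{E:Bounded}
\diam\pi(h\cyc)=O(1)\qquad\text{for all }h\notin E.
\end{equation}

\emph{Step 3: the projection axioms.} Let $\mathbf Y$ be the set of left cosets of~$E$. Each ball meets each coset in a finite set. So we can define $p_Y(\phi)$ as the set of points of $Y$ nearest to $\phi$, and $p_Y(X)$ as the union of these sets over $\phi\in X$. These projections are $G$-equivariant. For the moment we measure diameters with~$d$.

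Every point of $hE$ is within $O(1)$ of $h\cyc$. By \eqref{E:ToAxis}, the set $p_E(\phi)$ therefore lies within $O(1)$ of $g^{\pi(\phi)}$. Together with \eqref{E:Bounded}, this proves (P0). It also shows that $d_E(X,W)=|\pi(\phi)-\pi(\psi)|+O(1)$ for all $\phi\in X$ and $\psi\in W$, when $X,W\ne E$. Denote by $\dist$ the infimal distance between two cosets. By \eqref{E:Across} and equivariance, there is a constant $\xi$ such that
\begin{equation}\label{E:Gain}
d_Y(X,W)>\xi\quad\Longrightarrow\quad\dist(X,W)\ge\dist(X,Y)+\dist(Y,W)+1.
\end{equation}
In this situation $\dist(X,W)$ is strictly the largest of the three distances, which proves (P1).

For (P2), fix $X$ and $W$. To each $Y$ with $d_Y(X,W)>2\xi$, associate the point $(\dist(X,Y),\dist(Y,W))$. By \eqref{E:Gain}, it lies in the square $[0,\dist(X,W)]^2$. If $Y'$ is another such coset, then $d_Y(X,Y')>\xi$ or $d_Y(Y',W)>\xi$, so by \eqref{E:Gain} the two points differ by at least $1$ in some coordinate. Hence there are finitely many such~$Y$.

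\emph{Step 4: the action.} We turn each coset into a copy of the Cayley graph of $E$ for a fixed finite generating set. This graph is quasi-isometric to a line, and by Step~1 its metric is quasi-isometric to the restriction of~$d$. So the axioms still hold, with a larger constant, and Theorem~\ref{T:BBF} gives an action of $G$ on a quasi-tree $\mathcal C(\mathbf Y)$. The element $g$ is loxodromic, because the Cayley graph of $E$ is isometrically embedded.

Let $o$ be the vertex $1\in E$, and suppose that $h$ moves $o$ and $g^Mo$ by at most~$\kappa$. Then the nearest point projection of $hE$ to $E$ contains points within $2\kappa$ of $o$ and of $g^Mo$. For large $M$ this forces $hE=E$. Only finitely many elements of $E$ move $o$ by at most $\kappa$, so $g$ is WPD.
\end{proof}

\section{Normal subgroups and generic elements}\label{S:Generic}

In this section we combine Theorem~\ref{T:WPD} with general results about WPD elements.

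\subsection{Normal subgroups}

\begin{corollary}
Let $\Gamma$ be $\Aut(A)$ or $\Tame(A)$.
\begin{itemize}
\item[(a)] For some $m\ge1$, the normal closure of $g^m$ in $\Gamma$ is a nontrivial, proper, free subgroup. In particular, $\Tame(\A_n)$ is not simple.
\item[(b)] Every infinite normal subgroup of $\Gamma$ is acylindrically hyperbolic. This applies, for $N\ge3$, to the kernel of $\Aut(\F_N)\to\Aut(\kk[x_0,\ldots,x_{N-1}])$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) By \cite[Theorem 8.7]{DGO}, a loxodromic WPD element has a positive power whose normal closure is free. The group $\Gamma$ itself is not free, since it contains the additive group of~$\kk$.

(b) Acylindrical hyperbolicity passes to infinite normal subgroups \cite[Corollary 1.5]{Osin}. The kernel in question is infinite, as it contains the automorphisms $x_0\mapsto x_0+c\,[x_1,x_2]$ for $c\in\kk$.
\end{proof}

\subsection{Random automorphisms have small centralizers}

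\begin{proposition}
Let $\Gamma\subset\Aut(A)$ be a finitely generated subgroup which contains $g$ and is not virtually cyclic. Consider the simple random walk on $\Gamma$ for a finite symmetric generating set. With probability tending to $1$ as $t\to\infty$, its position at time $t$ has virtually cyclic centralizer in the whole group $\Aut(A)$.
\end{proposition}

\begin{proof}
Since $\Gamma$ contains a loxodromic WPD element and is not virtually cyclic, it contains two independent loxodromic elements \cite{BF}. Maher and Tiozzo \cite{MT} prove the following for a group acting on a hyperbolic space: if the support of a finitely supported measure generates a semigroup containing two independent loxodromic elements and a loxodromic WPD element, then the associated random walk is loxodromic and WPD with probability tending to~$1$. We apply this to the action of $\Aut(A)$ given by Theorem~\ref{T:WPD}. The centralizer of a loxodromic WPD element is virtually cyclic \cite[Lemma 6.5 and Corollary 6.6]{DGO}.
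\end{proof}

\end{document}
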